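\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Lorentz gases with no measure of maximal entropy]{Finite Horizon Lorentz Gases with No Measure of Maximal Entropy in Dimension Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The collision map of a planar Sinai billiard with finite horizon always has a measure of maximal entropy. We prove that this fails in every dimension $d\ge3$. We construct a periodic Lorentz gas with finite horizon and disjoint round scatterers for which the variational principle holds, but the entropy of every invariant probability measure is strictly smaller than the topological entropy $h_*$. The number of points of period $n$ is $o(e^{nh_*})$. The entropy escapes to a periodic orbit with many tangencies. We show that an orbit which collects entropy there for a time $n$ must lose a time at least of order $\log n$, and need not lose more than $o(n)$.
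\end{abstract}

\maketitle

\section{Introduction}

For an Anosov diffeomorphism, the growth rate of the number of distinguishable orbits is the entropy of an invariant measure. Among smooth maps the existence of such a measure is very robust. Newhouse \cite{N} proved it for all $C^\infty$ maps of compact manifolds, and the counterexamples, beginning with \cite{Mi}, rely on finite smoothness. There is no comparable theorem for maps with discontinuities, where the main test case has been the collision map of a dispersing billiard.

In two dimensions the answer is positive. Baladi and Demers \cite{BD} defined the topological entropy $h_*$ of a finite horizon Sinai billiard map. Under a condition of sparse recurrence to the singularities, they constructed a unique measure of entropy $h_*$ and showed that there are at least $Ce^{nh_*}$ points of period $n$. Demers \cite{D} obtained such results, together with exponential mixing, for piecewise hyperbolic surface maps with bounded derivative and controlled complexity. Rates of mixing for billiards were obtained in \cite{DK}, and the flow was treated in \cite{BCD}; see \cite{DL} for a survey. Recently Climenhaga and Day \cite{CD} removed the recurrence condition: every planar finite horizon Sinai billiard map has a unique measure of maximal entropy.

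Much less is known in dimension $d\ge3$. The smooth invariant measure is ergodic when the scatterers are algebraic \cite{BCST}, and it mixes exponentially under a complexity assumption \cite{BT1}. Symbolic models are available for measures that do not approach the singularities too quickly \cite{ALP}. On the other hand, B\'alint and T\'oth \cite{BT2} found a three-dimensional table whose complexity grows exponentially. To our knowledge it has remained open whether a measure of maximal entropy always exists.

We show here that it need not, in any dimension $d\ge3$, even when all scatterers are balls. The construction has three ingredients.
\begin{itemize}
\item[(i)] The table has a planar periodic orbit $\Gamma$, each side of which is tangent to two rows of $K$ small balls. An orbit at a small distance $|u|$ from the plane sees both rows recede by an amount of order $|u|^2$. This allows it to graze a ball of its choice in each row. For large $K$ these choices produce more entropy than anything else on the table.
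\item[(ii)] The rows are placed asymmetrically, so that in one direction of travel the choices are available only while $|u|$ increases. A run of $n$ choices must therefore start at distance $e^{-cn}$ from $\Gamma$.
\item[(iii)] A grazing collision can square the distance to $\Gamma$, but can do no more. So an orbit can reach distance $e^{-cn}$ in time $o(n)$, but needs time at least $c\log n$.
\end{itemize}
The delay in (iii) is short enough that horseshoes have entropy arbitrarily close to $h_*$. It is long enough that the excursions to $\Gamma$, weighted by $e^{-h_*\cdot\text{length}}$, have small total weight, and this prevents any measure from attaining $h_*$.

Several of the underlying ideas come from earlier work. That an orbit with several tangencies can carry exponentially many itineraries is the discovery of \cite{BT2}. Long flights along a row of scatterers were used to produce large entropy in \cite{CT}. The square root in (iii) is the reason for the recurrence condition of \cite{BD}, and it drives the nonadapted measures of \cite{CDLZ}. Our final counting argument is the criterion for transience of a countable Markov shift, which was used for interval maps in \cite{Ru}. Constructing orbits by minimizing length is standard for open billiards \cite{Mo}.

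The paper is organized as follows. Section~\ref{sec:setting} contains the definitions and the main theorem. The table is built in Section~\ref{sec:table}. In Section~\ref{sec:upper} we count itineraries and prove that every invariant measure has entropy less than an explicit number $h$. In Section~\ref{sec:lower} we construct measures whose entropies tend to $h$.

\section{Setting, Definitions and Results}\label{sec:setting}

\subsection{The Lorentz gas}

A \emph{table} is a family of pairwise disjoint closed balls in $\R^d$ which is invariant under a cubic lattice and finite modulo that lattice. It has \emph{finite horizon} if every line meets the interior of a ball. Let $M$ be the set, modulo the lattice, of pairs $(x,v)$ with $x$ on the boundary of a ball, $|v|=1$ and $\la v,n(x)\ra>0$, where $n(x)$ is the outer unit normal. The \emph{collision map} $T$ follows the ray from $x$ in direction $v$ until it is about to enter the interior of a ball, and reflects it there. It is a Borel bijection of $M$. The segment between two collisions is a \emph{flight}.

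\begin{convention}\label{con:tangent}
We do not count tangencies as collisions. If they are counted, one obtains a map $\hat T$ whose first return map to $M$ is $T$. By Abramov's formula the entropy of a $\hat T$-invariant measure is at most that of the induced measure. The measures in Theorem~\ref{thm:main}(b) see no tangencies, so parts (a) and (b) of the theorem hold for $\hat T$ as well.
\end{convention}

\subsection{Itineraries and topological entropy}

The \emph{itinerary} of an orbit segment is the sequence of balls it hits, modulo the lattice. Let $\mathcal N_n$ be the number of itineraries of segments with $n$ flights. This sequence is submultiplicative.

\begin{defin}
The topological entropy of $T$ is $h_*=\lim_{n\to\infty}\frac1n\log\mathcal N_n$.
\end{defin}

We need a slightly wider class of broken lines. Let $(B_i)$ be a sequence of balls with centers $c_i$ and radii $\varrho_i$, with $B_{i+1}\ne B_i$. Given $x_i\in B_i$, put $\tau_i=|x_{i+1}-x_i|$, $v_i=(x_{i+1}-x_i)/\tau_i$ and $n_i=(x_i-c_i)/\varrho_i$. We call $(x_i)$ a \emph{chain}, with \emph{vertices} $x_i$, if
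\begin{equation}\label{eq:chain}
v_i-v_{i-1}=s_in_i,\qquad s_i\ge0,\qquad s_i=0\text{ unless }x_i\in\partial B_i .
\end{equation}
When $s_i>0$ this is the law of reflection. Thus orbits are chains, and a chain is an orbit without tangencies if all $s_i>0$ and its flights meet no other ball. Conditions \eqref{eq:chain} hold at a minimum of $\sum\tau_i$ with fixed ends. By compactness, every bi-infinite sequence $(B_i)$ therefore carries a chain.

The next lemma is a two-point version of the usual monotone quadratic form for dispersing billiards (see \cite{CM}).

\begin{lemma}\label{lem:flux}
Let $(x_i)$ and $(\tilde x_i)$ be chains with the same balls. Write $\Delta$ for differences and $E_i=\la\Delta x_i,\Delta v_i\ra$. Then
\begin{equation}\label{eq:flux}
E_{i+1}-E_i\ge\frac{\tau_i+\tilde\tau_i}{2}|\Delta v_i|^2+\frac{s_{i+1}+\tilde s_{i+1}}{2\varrho_{i+1}}|\Delta x_{i+1}|^2 .
\end{equation}
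If the chains are bi-infinite, then $\Delta v_i=0$ for all $i$, and $\Delta x_i=0$ whenever $s_i+\tilde s_i>0$.
\end{lemma}

\begin{proof}
We have $\la\Delta x_{i+1}-\Delta x_i,\Delta v_i\ra=(\tau_i+\tilde\tau_i)(1-\la v_i,\tilde v_i\ra)$, which is the first term. If $x$ is a boundary point of a ball of radius $\varrho$ and $\tilde x$ lies in the ball, then $\la x-\tilde x,n(x)\ra\ge|x-\tilde x|^2/2\varrho$. So $\la\Delta x_{i+1},\Delta v_{i+1}-\Delta v_i\ra$ is at least the second term.

For bi-infinite chains, $E_i$ is bounded and monotone, so $\sum|\Delta v_i|^2<\infty$. Hence $E_i\to0$ as $i\to\pm\infty$, and every increment vanishes.
\end{proof}

In particular an orbit is determined by its itinerary. So the partition of $M$ by the itinerary of one flight is a finite generator, and $h_\mu(T)\le h_*$ for every invariant probability measure $\mu$.

\subsection{Statement of main results}

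\begin{theorem}\label{thm:main}
For every $d\ge3$ there is a finite horizon table in $\R^d$ with the following properties.
\begin{itemize}
\item[a)] Every $T$-invariant Borel probability measure $\mu$ satisfies $h_\mu(T)<h_*$.
\item[b)] For every $\ve>0$ there is a compact invariant set, whose orbits have no tangencies, carrying an ergodic measure of entropy greater than $h_*-\ve$.
\item[c)] $\sum_{n\ge1}\#\{x:T^nx=x\}\,e^{-nh_*}<\infty$.
\end{itemize}
In particular $h_*=\sup_\mu h_\mu(T)$, and $T$ has no measure of maximal entropy.
\end{theorem}

Parts (a) and (c) are proved in Section~\ref{sec:attain}, and part (b) in Section~\ref{sec:end}.

\begin{remark}
The last conclusion does not depend on how topological entropy is defined. The table is very degenerate, and the theorem makes no claim about typical tables or about the billiard flow.
\end{remark}

\section{Construction of the Table}\label{sec:table}

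The parameters are chosen in the order $N$, $\delta_1$, $\rho$, $\delta_0$, $K$, each sufficiently large or small in terms of the previous ones. We write $C_0$ for absolute constants. The constants $C$, $c$ and those implied by $O(\cdot)$ are independent of $K$, while $C_K$ may depend on $K$. Values may change from line to line.

\subsection{The polygon and its mirrors}

Write $\R^d=\Pi\times\R^{d-2}$, where $\Pi$ is a plane, and let $u$ be the coordinate in $\R^{d-2}$. Let $\Gamma\subset\Pi$ be an oriented regular polygon with $N$ sides of length $1$, where $N$ is even. At each corner place a ball of radius
\[
R=\tfrac89\sin(\pi/N)
\]
outside $\Gamma$, centered in $\Pi$, so that $\Gamma$ reflects off it at that corner. These balls are the \emph{mirrors}.

Near each side we use orthonormal coordinates $(t,y,u)$, where $t\in[0,1]$ is length along the side. We orient the $y$-axes so that each reflection carries the $y$-axis of one side to that of the next, which is possible because $N$ is even. We call $y$ the \emph{height}, and a prime denotes $d/dt$.

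At a vertex of a chain on a ball of radius $\varrho$ centered in $\Pi$, \eqref{eq:chain} gives the exact relation
\begin{equation}\label{eq:u}
v_u^{\rm out}-v_u^{\rm in}=(s/\varrho)\,u
\end{equation}
for the $u$-component of the velocity. For $\Gamma$ itself, $s/R=9/4$ at each mirror. The corresponding coefficient in the plane is
\[
A=\frac{2}{R\sin(\pi/N)}=\frac{9}{4\sin^2(\pi/N)},
\]
which we make large by the choice of $N$.

\begin{lemma}\label{lem:mirror}
Suppose a broken line goes from a point $(1-\tau_-,y_-,u_-)$ near one side, reflects off the mirror, and goes to a point $(\tau_+,y_+,u_+)$ near the next side. Suppose that $\tau_\pm\in[\frac1{20},1]$ and that it stays within $\delta_1$ of $\Gamma$. Then $2.2\le s/R\le2.3$. The \emph{end heights}, meaning the heights of the incoming line at $t=1$ and of the outgoing line at $t=0$, are both
\begin{equation}\label{eq:mirror}
\frac{y_-/\tau_-+y_+/\tau_+}{A+1/\tau_-+1/\tau_+}+O\big(y_-^2+y_+^2+|u_-|^2+|u_+|^2\big).
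\end{equation}
In particular their absolute values are at most $\frac{21}{A}(|y_-|+|y_+|)+C(|u_-|^2+|u_+|^2)$.
\end{lemma}

\begin{proof}
The reflection point is unique and depends smoothly on the two endpoints. To first order the variables $y$ and $u$ decouple, $y$ is continuous at the mirror, and $y'$ jumps by $Ay$. This is the mirror equation of geometric optics (see \cite{CM}). Solving it for the given endpoints yields \eqref{eq:mirror}.
\end{proof}

\subsection{The remaining scatterers}

Let $r=1/(60K)$. On every side place $2K$ balls of radius $r$, called \emph{beads}. The \emph{lower row} $B_1^-,\dots,B_K^-$ and the \emph{upper row} $B_1^+,\dots,B_K^+$ have centers
\[
(0.1+3ri,\,-r,\,0)\qquad\text{and}\qquad(0.2+3ri,\,r,\,0),\qquad i=1,\dots,K,
\]
respectively. All beads are tangent to $\Gamma$. A bead is \emph{interior} if $1<i<K$. With
\[
q=|u|^2/2r,
\]
the lower beads lie in $\{y\le-q\}$ and the upper beads lie in $\{y\ge q\}$.

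Fix a unit vector $e\in\R^{d-2}$. Near one side, called side $0$, place two balls $D_0$ and $D_1$ of radius $\rho/10$, with centers $(0.25,-\rho,0)$ and $(0.5,0,\rho e)$. Repeat everything periodically, with an integer period much larger than $N$. It remains to make the horizon finite.

\begin{lemma}\label{lem:packing}
For every $\delta\in(0,\frac12)$ there is a $\Z^d$-periodic family of disjoint closed balls of radius less than $\delta$ such that every segment of length $\delta$ meets the interior of one of them.
\end{lemma}

\begin{proof}
Take a Poisson process of intensity $m^d$ on $\R^d/\Z^d$. Keep the points that have no other point within $3/m$, and center a ball of radius $1/m$ at each. On a given segment, mark $\lfloor\delta m/10\rfloor$ points spaced $10/m$ apart. For each marked point consider the event that exactly one Poisson point lies within $4/m$ of it, and that this point lies within $1/2m$. These events are independent, with probability bounded below independently of $m$. So, except with probability $e^{-cm}$, some center lies within $1/2m$ of the segment. There is a $1/4m$-dense family of segments whose cardinality is polynomial in $m$. A union bound finishes the proof for large $m$.
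\end{proof}

Let $\mathcal H$ be the union of the copies of $\Gamma$ and of the mirrors. If $\delta_1$ is small, then every line contains a point at distance more than $10\delta_1$ from $\mathcal H$. So does every segment joining beads on two different sides, of the same or of different copies of $\Gamma$. Apply Lemma~\ref{lem:packing} with $\delta=\delta_1$, and add to the table those balls that are at distance more than $\delta_1$ from $\mathcal H$. They do not depend on $K$. This completes the table, and we have:
\begin{itemize}
\item[(T1)] the horizon is finite, and the length of flights is bounded independently of $K$;
\item[(T2)] no flight joins beads on different sides.
\end{itemize}

\subsection{Passes and stretches}

A flight is \emph{$\ve$-close} to an oriented side if it lies within $\ve$ of the side and its direction is within $\ve$ of the direction of the side. We take $\delta_0<\rho/2$, so that a $\delta_0$-close flight begins and ends on beads or mirrors.

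A \emph{pass} is an orbit segment from one mirror to the next, all of whose flights are $\delta_0$-close to the same oriented side. A \emph{stretch} is a maximal run of consecutive passes. All passes of a stretch go around $\Gamma$ in the same direction, which we call positive if $t$ increases. An orbit segment from the end of one stretch to the beginning of the next is a \emph{gap}. A gap contains at least one flight.

\begin{lemma}\label{lem:row}
No flight joins two non-adjacent beads of a row. No orbit hits three consecutive beads of a row in succession, in monotone order.
\end{lemma}

\begin{proof}
Let $c_i$ be the centers, and let $i<l<j$ with $c_l=(1-\theta)c_i+\theta c_j$. The segment from $c_i+rn$ to $c_j+r\tilde n$ contains the point $c_l+r((1-\theta)n+\theta\tilde n)$, which lies in bead $l$. It lies in the interior unless $n=\tilde n$. If $n=\tilde n$, the segment cannot leave one bead and arrive at the other transversally. This proves the first claim.

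If an orbit reflects off bead $l$, the preceding and following collision points lie strictly outside the tangent hyperplane. So the segment joining them misses bead $l$, and they cannot lie on beads $l-1$ and $l+1$.
\end{proof}

Thus, in each row, a pass hits no bead, one bead, or two adjacent beads. We call any such choice for the two rows a \emph{symbol}. A symbol or a pass is \emph{perfect} if it uses exactly one bead of each row and both beads are interior.

Let $\omega$ be the positive root of
\begin{equation}\label{eq:omega}
\omega\big(1+K\omega+(K-1)\omega^2\big)^2=1,\qquad\text{and put } h=-\log\omega .
\end{equation}
Then $\omega\sim K^{-2/3}$. The \emph{weight} of an itinerary $w$ with $|w|$ flights is $\omega^{|w|}$. By \eqref{eq:omega} the weights of the symbols form a probability vector. The imperfect symbols have total weight $O(K^{-1/3})$. We will prove that $h_*=h$.

Finally we record the behavior of $u$ along a stretch. By \eqref{eq:u}, $\la u,v_u\ra$ is nondecreasing and $|u|$ is a convex function of arc length. If $\la u,v_u\ra\ge0$ just before a mirror, then $\la u,v_u\ra\ge2.2|u|^2$ just after it. Together with time reversal this gives:
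\begin{equation}\label{eq:double}
\parbox{0.82\textwidth}{If $\la u,v_u\ra\ge0$ just before a mirror, then $|u|$ at least doubles over each later pass of the stretch. If $\la u,v_u\ra\le0$ just after a mirror, then $|u|$ at least halves over each earlier pass.}
\end{equation}

\section{Growth Lemmas and the Upper Bound on Entropy}\label{sec:upper}

\subsection{The weight of gaps}

Call a collision \emph{free} if it is with an interior bead and the preceding collision is not in the same row. By (T1) and Lemma~\ref{lem:row}, given the current ball, there are $O(K)$ possibilities for a free next collision and $O(1)$ for a non-free one.

\begin{lemma}\label{lem:heavy}
A flight between two free collisions belongs to a pass.
\end{lemma}

\begin{proof}
By (T2) the flight joins the two rows of one side, so it makes an angle $O(r)$ with that side. Define the offset of a point as its distance from the line through the centers of a given row. Suppose a flight making an angle $O(\alpha)$ with the side meets a bead at offset at least $r(1-O(\alpha))$. Then the normal there has $t$-component $O(\sqrt\alpha)$, so the orbit is deflected by $O(\sqrt\alpha)$.

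Our flight ends on an interior bead. Shortly before that, it passes the center of the adjacent bead at offset at least $r$. So it ends at offset at least $r(1-O(r))$, and the next flight makes an angle $O(r^{1/2})$ with the side. By Lemma~\ref{lem:row} that flight either reaches the mirror or ends on the next bead, at offset at least $r(1-O(r^{1/2}))$. In the second case the following flight makes an angle $O(r^{1/4})$, and by Lemma~\ref{lem:row} it reaches the mirror. The same argument applies in backward time.
\end{proof}

\begin{lemma}\label{lem:gap}
The itineraries $w$ of gaps satisfy $\sum\omega^{|w|}\le CK^{-1/3}$ and $\sum|w|\omega^{|w|}<\infty$. The segments of $m$ flights, none of which belongs to a pass, have at most $C_K2^{-m/2}e^{hm}$ itineraries.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:heavy} such segments have no two consecutive free collisions. A gap ends on a mirror. So its collisions after the first split into groups, each consisting of one non-free collision, or of a free collision followed by a non-free one. Given the current ball, the possible groups have total weight $O(\omega+K\omega^2)=O(K^{-1/3})$. A gap contains at least one group, and each group has at most two flights. All three claims follow by summing geometric series.
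\end{proof}

\subsection{The weight of stretches}

In this subsection all passes are positive.

\begin{lemma}\label{lem:middle}
Suppose a flight joins an interior lower bead to an interior upper bead, and $|u|+|u'|\le U\le r^2$ along it. Then $|y|+|y'|\le C_0U^2/r$ along it, and $q\le y\le q+C_0U^2$ at its end.
\end{lemma}

\begin{proof}
The flight starts at a height in $[-2r,0]$ and ends at a height in $[0,2r]$, so $y'\ge0$. Let $t_1$ be the $t$-coordinate of the center of the next lower bead. At $t_1$ the flight is not inside that bead, so either $y\ge-q-rU^2$ or $y\le-2r+U^2/r$. In the second case $y'\ge r$, and the flight would start at a height at most $-2r+r^3-2r^2<-2r$. This is impossible.

In the same way $y\le q+rU^2$ at the center $t_2$ of the upper bead preceding the one that is hit. Since $t_2-t_1\ge0.05$ and $q\le U^2/2r$, we get $y'\le C_0U^2/r$. The ends of the flight are within $4r$ of $t_1$ and $t_2$ in the $t$-direction, and $|q'|\le U^2/r$. The lemma follows.
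\end{proof}

The next lemma is the source of the asymmetry in time.

\begin{lemma}\label{lem:outward}
Suppose two consecutive passes are perfect, and $|u|+|u'|\le r^2$ along both. Then $\la u,v_u\ra>0$ just after the mirror between them.
\end{lemma}

\begin{proof}
Consider the four flights from the lower bead of the first pass to the upper bead of the second. Let $U$ be the maximum of $|u|+|u'|$ on them, and let $Q=U^2/r$. We have $U>0$, since otherwise the first flight would lie on $\Gamma$ by Lemma~\ref{lem:middle}, and its ends would be tangencies.

By Lemmas~\ref{lem:middle} and \ref{lem:mirror}, $|y|+|y'|\le C_0Q$ on all four flights. The end heights at the mirror are at most $(C_0/A+O(r))Q$ in absolute value. At the two beads inside the segment the normal is almost parallel to the $y$-axis, so $s/r\le C_0Q/r\le C_0r^2$. By \eqref{eq:u}, the quantity $|u|+|u'|$ therefore varies by at most an absolute factor over the four flights.

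From now on evaluate $t,u,u',q,q'$ at the start of the second flight, which goes from an interior upper bead to the mirror. Put $b=1-t\ge0.74$. This flight starts at a height at least $q$. It passes below the next upper bead, whose center lies between $2r$ and $4r$ further on. Comparing heights at these two places gives $y'\le q'+C_0U^2$. On the other hand it starts at a height at most $q+C_0U^2$, so $by'\ge-q-(C_0/A+O(r))Q$. Multiplying the resulting lower bound on $q+bq'$ by $2r$, we obtain
\[
|u|^2+2b\la u,u'\ra\ge-\ve\,(|u|^2+|u'|^2),\qquad\ve=C_0/A+O(r).
\]
Hence $u_1=u+bu'$ satisfies $|u_1|^2\ge b^2|u'|^2-\ve(|u|^2+|u'|^2)$. For small $\ve$ this gives $|u'|\le1.5|u_1|$. Up to an error $O(U^3)$, $u_1$ is the value of $u$ at the mirror. Since $s/R\ge2.2$ there, \eqref{eq:u} gives $\la u,v_u\ra\ge\frac12|u_1|^2>0$ after the reflection.
\end{proof}

We now consider stretches that have a beginning. We number their passes $0,1,\dots$, and pass $j$ starts at mirror collision $j$.

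\begin{lemma}\label{lem:root}
If pass $k$ is perfect, then $|u|+|v_u|\ge\exp(-C(32^k+j)\log K)$ on pass $j$, for every $j\ge k$.
\end{lemma}

\begin{proof}
Suppose a flight is $\ve$-close to a side. If it starts on a bead, the normal there has $t$-component at most $\sqrt{2\ve/r}$, so the deflection is $O(\sqrt{K\ve})$. If it starts on a mirror, the preceding flight is $O(\ve)$-close to the preceding side. In either case the preceding flight is $C\sqrt{K\ve}$-close, provided this number is at most $\delta_0$. After $i$ steps back, the closeness is at most $C^2K\ve^{2^{-i}}$.

A pass has at most five flights, and pass $0$ is not preceded by a pass. So if some flight of pass $k$ is $\ve$-close, then $C^2K\ve^{2^{-5k-10}}\ge\delta_0$. That is, $\ve\ge\exp(-C32^k\log K)$.

Let $U$ be the maximum of $|u|+|u'|$ on the middle flight of pass $k$. By Lemma~\ref{lem:middle}, either $U>r^2$ or this flight is $C_0U$-close. So $U\ge\exp(-C32^k\log K)$. By \eqref{eq:u}, each later flight and collision changes $|u|+|v_u|$ by a factor at most $CK$.
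\end{proof}

\begin{proposition}\label{prop:stretch}
The itineraries $w$ of finite stretches, in both directions, satisfy
\[
\sum\omega^{|w|}\le C(\log K)^2\qquad\text{and}\qquad\sum|w|\,\omega^{|w|}<\infty .
\]
\end{proposition}

\begin{proof}
By time reversal it suffices to consider positive stretches. Choose $k_*=O(\log K)$ with $2^{2-k_*}\le r^3$. Given a sequence of symbols, let $k$ be the index of the first perfect one. Let $j$ be the least index at least $k_*$ such that symbols $j$ and $j+1$ are both perfect. We claim that if a stretch has $n$ passes, then every infinite extension of its sequence of symbols satisfies
\begin{equation}\label{eq:length}
n\le n_*:=C(32^k+j)\log K .
\end{equation}

We may assume $n>j+3$. Suppose that $\la u,v_u\ra\le0$ just after mirror collision $j+2$. By \eqref{eq:double}, $|u|\le2^{-j}$ on passes $j$ and $j+1$. Each of their flights advances $t$ by at least $r$, so $|u|+|u'|\le r^2$ there. Lemma~\ref{lem:outward} then contradicts the monotonicity of $\la u,v_u\ra$.

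So $\la u,v_u\ra>0$ after collision $j+2$. The next flight has length at least $1/20$. By Lemma~\ref{lem:root}, $|u|\ge\exp(-C(32^k+j)\log K)$ at mirror collision $j+3$. From then on $|u|$ at least doubles with each pass, and it remains below $\delta_0$. This proves \eqref{eq:length}.

Let $\mathbb P$ be the product measure on sequences of symbols given by their weights. The weight of a finite sequence is the probability of its cylinder. So the stretches with $n$ passes that start at a given mirror have total weight at most $\mathbb P(n_*\ge n)$. We have
\[
\mathbb P(k\ge i)\le(CK^{-1/3})^i,\qquad\mathbb P(j\ge k_*+2i)\le(CK^{-1/3})^i .
\]
For large $K$ it follows that $\mathbb E\,n_*\le C(\log K)^2$ and $\mathbb E\,n_*^2<\infty$. Since $|w|\le5n$, summing over $n$ gives both claims.
\end{proof}

\subsection{No measure attains $h$}\label{sec:attain}

Let $\mathcal W$ be the set of itineraries of segments formed by a finite stretch and the gap following it. By Lemma~\ref{lem:gap} and Proposition~\ref{prop:stretch}, for large $K$,
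\begin{equation}\label{eq:half}
\sum_{w\in\mathcal W}\omega^{|w|}\le CK^{-1/3}(\log K)^2\le\tfrac12,\qquad\sum_{w\in\mathcal W}|w|\,\omega^{|w|}<\infty .
\end{equation}

\begin{proposition}\label{prop:upper}
Every invariant probability measure satisfies $h_\mu(T)<h$. Moreover $h_*\le h$, and $\sum_n\#\{x:T^nx=x\}\,e^{-nh}<\infty$.
\end{proposition}

\begin{proof}
By the ergodic decomposition we may assume that $\mu$ is ergodic. Let $S\subset M$ be the set of points at which a stretch begins.

Suppose first that $\mu(S)>0$. Partition $S$ according to the itinerary $w\in\mathcal W$ up to the first return, and let $p_w$ be the normalized measures of the pieces. By Lemma~\ref{lem:flux} this partition generates for the first return map. By Jensen's inequality, \eqref{eq:half} and Kac's formula,
\[
-\sum p_w\log p_w\le h\sum p_w|w|+\log\sum\omega^{|w|}\le\frac{h}{\mu(S)}-\log2 .
\]
Abramov's formula gives $h_\mu(T)\le h-\mu(S)\log2<h$.

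Now suppose that $\mu(S)=0$. By recurrence, either almost every orbit contains no pass, or almost every orbit is one bi-infinite stretch. In the first case $h_\mu(T)\le h-\frac12\log2$ by Lemma~\ref{lem:gap}. In the second case $\Gamma$, with vertices added at its tangencies, is a chain with the same balls as the orbit. By Lemma~\ref{lem:flux} the orbit is $\Gamma$, and the entropy is zero.

To bound $\mathcal N_n$, cut an orbit segment at the beginnings and ends of stretches. All pieces but the first and last are complete stretches and gaps. The first and last pieces lie within a stretch or avoid all passes. If such a piece has $m$ flights, it has at most $C_Ke^{hm}$ possible itineraries, by \eqref{eq:omega} and Lemma~\ref{lem:gap}. By \eqref{eq:half}, $\mathcal N_n\le C_Kn^2e^{hn}$.

Finally, a periodic point whose orbit meets $S$ is determined by a finite sequence in $\mathcal W$ and a position in its first word. By \eqref{eq:half} these data have finite total weight. Periodic points whose orbits contain no pass have finite total weight by Lemma~\ref{lem:gap}. The remaining periodic points lie on $\Gamma$.
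\end{proof}

Parts (a) and (c) of Theorem~\ref{thm:main} follow once we show that $h_*\ge h$, which we do next.

\section{Construction of Measures with Entropy Close to $h$}\label{sec:lower}

Fix a large $K$. Let $L$ be a large multiple of $N$ and put $\ell=\lceil L^{2/3}\rceil$. In this section $o(1)$ refers to $L\to\infty$ with $K$ fixed, uniformly over the itineraries considered.

Let $M_j$ be the mirror at the start of side $j$ modulo $N$. A \emph{block} is a sequence of balls
\[
D_0,\ B_K^+,\ M_1,\ w_1,\ M_2,\ w_2,\ \dots,\ M_{L-1},\ w_{L-1},\ M_L,\ D_1 .
\]
Here the first bead is on side $0$, and $w_j$ is a symbol on side $j$. We require $w_j=(B_K^-,B_K^+)$ for $j\le\ell$, and that $w_j$ be empty for $j>L-\ell$. The other symbols are arbitrary. An \emph{admissible itinerary} is a bi-infinite concatenation of blocks, read alternately forwards and backwards, in which consecutive blocks share a visit to $D_0$ or $D_1$.

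All these balls are centered in $\Pi\times\R e$. By minimizing length in this three-dimensional space, we obtain a chain in it for each admissible itinerary. From now on $u$ is the scalar coordinate along $e$.

\begin{proposition}\label{prop:real}
If $L$ is large, each such chain is a billiard orbit without tangencies.
\end{proposition}

By time reversal it suffices to study a block read forwards. We call the part of the chain between $M_j$ and $M_{j+1}$ pass $j$, although we do not yet know that it belongs to an orbit. Passes $0$ and $L$ are the single flights from the first bead to $M_1$ and from $M_L$ to $D_1$.

\subsection{A priori bounds}

\begin{lemma}\label{lem:apriori}
There are $C$ and $\lambda\in(0,1)$, depending only on $N$, such that pass $j$ lies within
\[
\ve_j:=C(r\lambda^j+\rho\lambda^{L-j})
\]
of its side. Its flights adjacent to mirrors make an angle at most $\ve_j$ with the side, and the others an angle at most $\ve_j/\sqrt r$.
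\end{lemma}

\begin{proof}
Compare the chain, from the first bead to $D_1$, with $\Gamma$. We give $\Gamma$ vertices at the relevant tangencies, and a last vertex at $t=\frac12$. The two initial points are within $2r$ of each other, and the two final points are within $2\rho$.

Fix $k$, multiply the increments \eqref{eq:flux} in pass $j$ by $\lambda^{2|j-k|}$, and add. The resulting lower bound $\Sigma$ contains $\frac12\tau|\Delta v|^2$ for every flight and $|\Delta x|^2$ for every mirror, each with its weight. Now sum by parts. Each mirror contributes a weighted term of size at most $(\lambda^{-2}-1)|\Delta x||\Delta v|$, and the flights adjacent to mirrors have length at least $1/20$. So these terms add up to at most $\Sigma/4$ if $\lambda$ is close to $1$. By the Cauchy--Schwarz inequality, the two boundary terms are at most $\Sigma/4+C(r^2\lambda^{2k}+\rho^2\lambda^{2(L-k)})$. Hence $\Sigma\le C(r^2\lambda^{2k}+\rho^2\lambda^{2(L-k)})$. The terms of $\Sigma$ belonging to pass $k$ give the lemma, since every flight has length at least $r$.
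\end{proof}

We chose $\rho$ small in terms of $\delta_1$. So the chain stays in the $\delta_1$-neighborhood of $\Gamma$, it reflects off every mirror, and Lemma~\ref{lem:mirror} applies. It also reflects off $D_0$, $D_1$ and the first bead, since it changes direction there. The flight from $D_0$ is almost parallel to the $y$-axis and reaches $B_K^+$ on the side facing away from the rest of the row. So it meets no other bead.

Let $u_j$ be the value of $u$ at $M_j$, let $Q_j=u_j^2/2r$, and let $\kappa=v_u/u$.

\begin{lemma}\label{lem:profile}
Along the block $u>0$, and $C_K^{-1}4^{j-L}\le u_j\le C_K4^{j-L}$. Just after each mirror $\kappa\le3.8$. For $j\ge\ell/2$, $u$ increases along pass $j$ and $Q_{j+1}\le30Q_j$. For $\ell/2\le j\le L-\ell$ we have $u=u_j(1+3t+o(1))$ on pass $j$.
\end{lemma}

\begin{proof}
Consider our block together with the one preceding it, and number the mirrors of the latter $-L,\dots,-1$. Between the two visits to $D_1$, all balls are centered in $\Pi$. So $u$ is a piecewise linear function of arc length which solves the linear equation \eqref{eq:u}, with nonnegative coefficients. Its boundary values lie in $[0.9\rho,1.1\rho]$. Write $u=u^++u^-$, where $u^+$ and $u^-$ solve the same equation and vanish at the first and second visit respectively. Then $u^+$ is positive and increasing, and $u^-$ is positive and decreasing.

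Let $\kappa_j$ be the logarithmic derivative of $u^+$ just after mirror $j$. It lies in $[2,C_0]$. By Lemma~\ref{lem:apriori},
\[
\kappa_{j+1}=\frac{\kappa_j}{1+\kappa_j}+\frac94+\eta_j,\qquad\frac{u^+_{j+1}}{u^+_j}=1+\kappa_j+\eta_j',
\]
where $|\eta_j|+|\eta'_j|\le C_K(\lambda^{|j|}+\lambda^{L-|j|})$. Near $D_0$ we use only that the coefficients in \eqref{eq:u} are at most $2/r$. The unperturbed map contracts $[2,\infty)$ to its fixed point $3$. So $\sum|\kappa_j-3|\le C_K$, and $\kappa_j=3+o(1)$ for $\ell/2\le j\le L-\ell$. Hence $u^+_j$ is comparable to $4^{j-L}$. By symmetry $u^-_j$ is comparable to $4^{-j-L}$, and so is its derivative. Thus $u^-$ is negligible for $j\ge\ell/2$.

In our block the flight before each mirror has length at least $0.7$, and $u>0$ on it. So $\kappa\le1/0.7+2.3\le3.8$ after the mirror. For $j\ge\ell/2$ the beads change $\kappa$ by $o(1)$, which gives $Q_{j+1}\le30Q_j$.
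\end{proof}

In particular $u$ and $u'$ are $o(1)$ on passes $j\le L-\ell$. Consider a vertex on a bead in such a pass, with $s>0$, lying on the hemisphere that faces $\Gamma$. Let $S$ be the larger value of $|y'|$ on its two flights. The normal is orthogonal to the sum of the two velocities, so its $t$-component is at most $S+\frac ur\max|u'|$ in absolute value. Therefore, at the vertex,
\begin{equation}\label{eq:depth}
q\le|y|\le(1+o(1))\,q+C_0rS^2 .
\end{equation}

The chain avoids $D_0$ and $D_1$, except at the prescribed visits. Indeed, between the first bead and $D_1$ all vertices not on mirrors have $|y|\le\rho/10$. Applying Lemma~\ref{lem:mirror} at the mirror with the largest end height shows that the end heights obey the same bound. Also $u\le\rho/2$ on every visit to side $0$ before the last. It remains to prove that the chain reflects off each prescribed bead and meets no other bead.

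\subsection{The approach to $\Gamma$}

Number the vertices on beads in passes $0,\dots,\ell$ by $i=0,\dots,2\ell$. The even ones lie on upper beads and the odd ones on lower beads. Let $a_i$ and $q_i$ be the values of $|y|$ and $q$ there, so that $0<q_i\le a_i\le2r$. Put $j_0=\lceil3\ell/4\rceil$.

\begin{lemma}\label{lem:descent}
In passes $j\le j_0$ the chain reflects off the prescribed beads and meets no other bead. Moreover $a_i\le4q_i$ for $|i-2j_0|\le3$.
\end{lemma}

\begin{proof}
For odd $i$, Lemma~\ref{lem:mirror} shows that the end heights at the mirror between vertices $i-1$ and $i$ are
\begin{equation}\label{eq:tailmirror}
c_-a_{i-1}-c_+a_i+O(r)(a_{i-1}+a_i),\qquad\text{where }\tfrac1{2A}\le c_\pm\le\tfrac{10}A .
\end{equation}
So $y$ decreases from each upper vertex to the next lower one. It clearly increases from each lower vertex to the next upper one. For $0<i<2\ell$ the chain therefore changes direction at vertex $i$, so $s>0$ there, and the normal points towards $\Gamma$. The two adjacent flights have $|y'|\le C_0(a_{i-1}+a_i+a_{i+1})$. By \eqref{eq:depth},
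\begin{equation}\label{eq:square}
a_i\le(1+o(1))\,q_i+C_0r\,(a_{i-1}+a_i+a_{i+1})^2,\qquad0<i<2\ell .
\end{equation}
In particular $a_i=O(r^3)$ for $i\ge1$. With \eqref{eq:tailmirror} this gives $|y'|\le C_0r/A$ after $M_1$, so $s/r\le C_0/A$ at these beads. By Lemma~\ref{lem:profile}, $\kappa\le4$ throughout passes $1,\dots,\ell$. Hence $q_{i+1}\le50q_i$ for $i\ge1$.

For $\ell\le i<2\ell$, Lemma~\ref{lem:apriori} and \eqref{eq:square} give
\[
a_i\le2q_i+\ve\max(a_{i-1},a_{i+1}),\qquad\ve=C_K\lambda^{\ell/2}.
\]
Iterate this $\lfloor\ell/4\rfloor$ times, starting from an index with $|i-2j_0|\le3$. We obtain $a_i\le3q_i+e^{-c\ell^2}$. Since $q_i\ge C_K^{-1}16^{-L}$ and $L=o(\ell^2)$, this proves $a_i\le4q_i$.

Next we claim that $a_{i+1}\le200a_i$ for $1\le i\le2j_0$. For $i=2j_0$ this follows from what we just proved. If $a_{i+2}\le200a_{i+1}$, then \eqref{eq:square} gives $a_{i+1}\le100a_i+O(r^2)(a_i+a_{i+1})$. So the claim follows by downward induction. Using \eqref{eq:square} once more,
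\begin{equation}\label{eq:excess}
a_i-q_i\le o(1)\,q_i+O(r^2)(a_{i-1}+a_i),\qquad1\le i\le2j_0 .
\end{equation}

The prescribed beads are the last ones in their rows. So we need only check that the flight arriving at vertex $i$ clears the earlier beads of that row. Let $S=|y'|$ on this flight, and evaluate $t$ and $q'$ at its end. We claim that
\begin{equation}\label{eq:steep}
S-q'\ge c\,(a_{i-1}+a_i).
\end{equation}
For even $i$ the flight advances $t$ by $b=0.1+O(r)$. Then $bS=a_{i-1}+a_i$, while $bq'\le0.85q_i$ because $\kappa\le4$. For odd $i$ we have $t=0.15+O(r)$, and \eqref{eq:tailmirror} gives $tS\ge a_{i-1}/(3A)+0.9a_i$. Here $u$ is linear from the mirror on, and $\kappa\le4$ at the mirror, so $tq'\le0.8q_i$. This proves \eqref{eq:steep} in both cases.

The earlier beads lie at least $r$ behind the vertex in the $t$-direction, in the region $\pm y\ge q$. The function $q$ is convex along the flight. So the flight avoids that region there, provided $r(S-q')>a_i-q_i$. This holds by \eqref{eq:excess} and \eqref{eq:steep}.
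\end{proof}

\subsection{The arbitrary symbols}

We first check that the profile of $u$ in Lemma~\ref{lem:profile} leaves room for every symbol.

\begin{lemma}\label{lem:room}
Let $q(t)=Q(1+3t)^2$ and fix a symbol. Consider a piecewise linear function on $[0,1]$ with end values in $[-Q/100,Q/100]$. Suppose its corners lie over the centers of the beads of the symbol, with value $-q$ at lower beads and $q$ at upper beads. Then, over the $t$-range of any other bead, the function exceeds $-q+crQ$ if the bead is lower, and is less than $q-crQ$ if it is upper.
\end{lemma}

\begin{proof}
All corners have $0.1\le t\le\frac14$. An edge from $t=0$ to a corner at $t$ has slope at least $(q(t)-Q/100)/t\ge q'(t)+Q$ in absolute value. An edge from a lower corner to an upper one has slope at least $13Q\ge q'+Q$. Since $q$ is convex, in both cases the distance from the edge to the graph on which it ends is at least $Q$ times the distance in $t$ to that corner.

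An edge leaving the last corner in a row moves away from that row, while $q$ increases at rate at least $6Q$. An edge between adjacent beads passes over no other bead. Over a lower row that is not visited the function is at least $-Q/100$, and over an upper row that is not visited it is at most $Q/100$, whereas $q\ge Q$. Finally, the $t$-range of any other bead is at distance at least $r$ from every corner.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
It remains to treat the passes $j>j_0$. Let $H_j$ be the maximum of $|y|$ on pass $j$, where the flights adjacent to mirrors are extended or truncated to $t=0$ and $t=1$. Lemmas~\ref{lem:descent} and \ref{lem:mirror} give $H_{j_0}\le C_0Q_{j_0}$. Also $H_L\le\rho/10\le Q_L/100$, because $u_L\ge\rho/5$ and $r$ is small.

For $j_0<j<L$, the maximum $H_j$ is attained at an end height or at a vertex with $s>0$ on a bead. The end heights are bounded by Lemma~\ref{lem:mirror}. At a bead, the slope $S$ in \eqref{eq:depth} is at most $2H_j/r$, and it is $o(1)$ by Lemma~\ref{lem:apriori}. So $|y|\le4Q_j+o(1)H_j$ there. Altogether,
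\[
H_j\le4Q_j+10^{-3}(H_{j-1}+H_j+H_{j+1}).
\]
We have $Q_{j\pm1}\le30Q_j$. Applying the inequality where $H_j/Q_j$ is largest shows that $H_j\le C_0Q_j$ for $j_0\le j\le L$. By Lemma~\ref{lem:mirror} again, the end heights of pass $j>j_0$ are at most $(C_0/A+O(r))Q_j\le Q_j/100$ in absolute value.

If $j>L-\ell$, no bead is prescribed. Then $|y|\le Q_j/100<q$ over both rows, so the pass meets no bead.

Now let $j_0<j\le L-\ell$. The prescribed beads at which $s>0$ form a symbol $\tilde w_j\subset w_j$. We now know that $S\le C_KQ_j$. So the corresponding vertices lie within $o(1)$ of the centers in the $t$-direction, and have $|y|=q+o(Q_j)$ by \eqref{eq:depth}. By Lemma~\ref{lem:profile}, $q=Q_j(1+3t)^2+o(Q_j)$. Hence the height along the pass is within $o(Q_j)$ of the function in Lemma~\ref{lem:room} for the symbol $\tilde w_j$. It follows that the pass meets no bead outside $\tilde w_j$. But it has a vertex in every bead of $w_j$. So $\tilde w_j=w_j$, and the proof is complete.
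\end{proof}

\subsection{Proof of the main theorem}\label{sec:end}

Let $\Lambda_L\subset M$ be the invariant set of orbits given by Proposition~\ref{prop:real}. By Lemma~\ref{lem:flux} there is exactly one orbit for each admissible itinerary. A limit of such orbits is again a chain in $\Pi\times\R e$ with an admissible itinerary, so it is again such an orbit. Thus $\Lambda_L$ is compact and contains no tangencies.

Choose all the arbitrary symbols independently, each with probability equal to its weight. This defines a Bernoulli measure for the first return map to the visits to $D_0$, and hence an ergodic $T$-invariant measure $\mu_L$ on $\Lambda_L$. Let $m\ge1$ be the mean number of flights of a symbol. A symbol with $|w|$ flights has probability $e^{-h|w|}$, so each symbol contributes entropy $hm$. A block has $L-2\ell$ arbitrary symbols and at most $C_0\ell$ other flights. By Abramov's formula,
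\[
h_{\mu_L}(T)\ge\frac{hm(L-2\ell)}{m(L-2\ell)+C_0\ell}\longrightarrow h\qquad\text{as }L\to\infty .
\]
Hence $h_*\ge h$, and so $h_*=h$ by Proposition~\ref{prop:upper}. This proves part (b) of Theorem~\ref{thm:main}. Parts (a) and (c) are now the remaining statements of Proposition~\ref{prop:upper}. \qed

\end{document}
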